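\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\bz}{{\bar z}}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}

\title{Quantization and instability of one-bubble singularities\\ of the harmonic map heat flow in dimension two}
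\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finite time singularities of the heat flow of maps from a closed surface to $\Sp$, the basic case of the Yang-Mills-Higgs flow with a compact symplectic fiber. No symmetry is assumed. We show that if a single bubble of degree $\pm1$ forms at the first singular time $T$, then its scale is $(T-t)^{k+o(1)}$ for a positive integer $k$, and that the initial maps which lead to such a singularity form a meager set. As a consequence, the flow of a generic map of degree one with energy less than $12\pi$ is smooth for all time.
\end{abstract}

\section{Introduction}

Let $(\Si,g)$ be a closed oriented Riemannian surface, and consider a bundle over $\Si$ whose fiber is a compact symplectic manifold with a Hamiltonian action of a compact group $G$. Song and Wang \cite{SW} proved that the Yang-Mills-Higgs flow on such a bundle has a global weak solution. It is smooth apart from finitely many points, where harmonic spheres bubble off in the fiber. They present this as a weak form of the theorem of R{\aa}de \cite{R}, by which the Yang-Mills flow over a surface is smooth for all time. The Yang-Mills flow is now known to remain smooth even in its critical dimension \cite{W1}. The singularities in \cite{SW} come from the section, and they are already present when $G$ is trivial and the fiber is the round sphere $\Sp\subset\mathbb R^3$. In that case the flow is
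\begin{equation}\label{e:flow}
u_t=\Delta u+|\na u|^2u,\qquad u(\cdot,0)=u_0\in C^\infty(\Si,\Sp),
\end{equation}
the gradient flow of $E(u)=\frac12\int_\Si|\na u|^2$, and the weak solution is that of Struwe \cite{St}. These existence theorems leave two basic questions open. How fast does a bubble form? And are singularities typical, or does the conclusion of R{\aa}de's theorem hold for most initial data?

Let us recall what is known. Chang, Ding and Ye \cite{CDY} found the first finite time singularities of \eqref{e:flow}, among equivariant maps. Van den Berg, Hulshof and King \cite{BHK} predicted by formal asymptotics that a bubble of degree one shrinks like $(T-t)^k$, $k=1,2,\dots$, up to logarithms. Rapha\"el and Schweyer \cite{RS1,RS2} constructed equivariant solutions on $\mathbb R^2$ with these rates. D\'avila, del Pino and Wei \cite{DPW} constructed solutions with $k=1$ on planar domains without symmetry, and showed that they persist under a codimension one set of perturbations. Van den Berg and Williams \cite{BW} gave formal and numerical evidence that the blow-up is unstable: a nearby solution rotates its bubble quickly and stays smooth. A related codimension one phenomenon for Schr\"odinger maps appears in \cite{MRR}. For arbitrary singular solutions, the available results concern the number of bubbles in the equivariant class \cite{K}, upper bounds for the scale \cite{AHM,SWa,T}, and the regularity of the limit map \cite{SWa,W2,RWW}; see also \cite{HLS}. To our knowledge, neither the quantization of the rate nor the instability has been proved for general solutions.

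We prove both statements for all singularities with one bubble.

\begin{defn}
Let $[0,T)$ be the maximal interval on which the solution of \eqref{e:flow} is smooth. We call $T$ a \emph{simple singular time} if $T<\infty$ and
$\lim_{t\uparrow T}E(u(t))=E(u(T))+4\pi$, where $u(T)$ is the weak limit of $u(t)$.
\end{defn}

The loss of energy at a singular time is a positive multiple of $4\pi$. Thus $T$ is simple exactly when one bubble forms and its degree is $\pm1$.

\begin{thm}\label{main}
Let $(\Si,g)$ be a closed oriented surface with a smooth metric.
\begin{itemize}
\item[i)] Suppose that $T$ is a simple singular time. There are a conformal coordinate $z$ near the singular point, a stereographic coordinate $w$ on $\Sp$ (of either orientation), and complex functions $x(t)$, $p(t)$ such that $u(t)$ is asymptotic to $w=p(t)/(z-x(t))$ at the scale $|p(t)|$, in the sense of Lemma \ref{l:structure}(i). Moreover, there is an integer $k\ge1$ such that
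\begin{equation}\label{e:regvar}
\lim_{\tau\downarrow0}\frac{p(T-\theta\tau)}{p(T-\tau)}=\theta^k\qquad\text{locally uniformly in }\theta\in(0,1].
\end{equation}
In particular $\norm{\na u(t)}_{L^\infty}=(T-t)^{-k+o(1)}$.
\item[ii)] The initial maps whose first singular time is simple form a meager subset of $C^\infty(\Si,\Sp)$. Hence, for a generic initial map, either the flow is smooth for all time or it loses at least $8\pi$ at its first singular time.
\item[iii)] Among the maps of degree $\pm1$ with $E(u_0)<12\pi$, those whose flow is smooth on $\Si\times[0,\infty)$ form a dense $G_\delta$ set.
\end{itemize}
\end{thm}

Only the initial map is perturbed in ii) and iii). Part iii) is a generic regularity theorem in the spirit of \cite{CM}, although every bubble here minimizes the energy. We expect it to hold for all energies and degrees, but we do not prove this: our arguments use the fact that there is only one bubble. We also do not treat nontrivial $G$, and we do not determine the logarithmic factor in the rate.

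The mechanism is the one suggested in \cite{BW}. The complex scale obeys approximately
\[
\frac{d}{dt}\Big(p\,\log\frac{\sqrt{T-t}}{|p|}\Big)=2a(t),
\]
where $a$ is the antiholomorphic derivative of the map outside the bubble. A singularity occurs when the plane curve $p(t)$ hits the origin, and this should be exceptional. The main obstacle is that $p$ might vanish to infinite order at $T$, passing close to the origin so often that the linearized flow cannot be controlled. We exclude this by using the analyticity of the flow in time. To separate $a$ from the bubble with errors proportional to $|p|$, however small $|p|$ may be, we compare $u$ with a smooth map that follows it by feedback. This device is borrowed from data assimilation \cite{AOT}.

The paper is organized as follows. Section 2 describes the solution near a simple singularity. In section 3 we construct the smooth background map, and in section 4 we derive the equation for $p$. Section 5 excludes vanishing to infinite order, and section 6 proves part i) of Theorem \ref{main}. Section 7 treats the linearized flow. Parts ii) and iii) are proved in section 8.

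\section{Preliminaries}

Let $z$ be a conformal coordinate with $g=e^{2\varphi}|dz|^2$, and write $u$ as a function $w$ by stereographic projection. We represent a section of $u^*T\Sp$ by its coefficient $\xi$ with respect to $\p_w$, and put
\[
\ip{\xi,\xi'}_u=\frac{\xi\bar\xi'}{(1+|w|^2)^2},\qquad D_\bullet=\p_\bullet-\Ga_\bullet,\qquad \Ga_\bullet=\frac{2\bar w\,\p_\bullet w}{1+|w|^2},\qquad \beta=w_z,\quad\ga=w_\bz .
\]
Norms of sections are taken with respect to $\ip{\cdot,\cdot}_u$. The flow reads
\begin{equation}\label{e:complex}
e^{2\varphi}w_t=4D_z\ga,\qquad D_t\ga=4D_\bz\big(e^{-2\varphi}D_z\ga\big).
\end{equation}
Since $[D_z,D_\bz]=2(|\beta|_u^2-|\ga|_u^2)$, every compactly supported section satisfies
\begin{equation}\label{e:bochner}
\norm{D_z\xi}_2^2=\norm{D_\bz\xi}_2^2+2\int\big(|\beta|_u^2-|\ga|_u^2\big)|\xi|_u^2 .
\end{equation}
For the same reason $e=|\bar\p u|^2$ satisfies $(\p_t-\Delta)e\le C(e+e^2)$; see \cite{SWa}. The linearized flow is $D_tv+Jv=0$, where
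\begin{equation}\label{e:jacobi}
e^{2\varphi}Jv=-4D_zD_\bz v-8(1+|w|^2)^{-2}(\bar\ga v-\beta\bar v)\ga .
\end{equation}

We use the following standard facts \cite{St,Q,DT,LW}. If the energy on a disc of radius $\rho$ stays below a fixed constant during a time interval of length $\rho^2$, then $|\na^ju|\le C_j\rho^{-j}$ on a smaller backward parabolic disc ($\ep$-regularity). At a finite singular time, $u(t)$ converges smoothly outside a finite nonempty set. At least one harmonic sphere bubbles off at each point of this set, and the loss of energy is the sum of the energies of the bubbles. Each bubble is holomorphic or antiholomorphic and has energy $4\pi|\deg|$. Recall also that $E=E_\p+E_{\bar\p}$ with $E_\p-E_{\bar\p}=4\pi\deg u$.

Suppose that $w(\cdot,t)$ has a single pole $x(t)$ in a coordinate disc. Fix a smooth radial function $b$, supported in the unit disc, with $\int|\xi|^2b\,dA=1$. Let $\Theta$ be the $2$-form $\bar\xi\,b(\xi)\,dA_\xi$ on $\Sp$, where $\xi=1/w$. We define, integrating over the coordinate disc,
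\begin{equation}\label{e:p}
p(t)=\int z\,u(t)^*\Theta .
\end{equation}
This returns $p$ for the map $w=p/(z-x)$. Its first variation is
\begin{equation}\label{e:dp}
dp[v]=-\int dz\wedge u^*(\iota_v\Theta).
\end{equation}

\noindent\emph{Notations}: We write $\tau=T-t$, $s=\log(1/\tau)$, $\la=|p(t)|$, $r=|z-x(t)|$, $\D_\rho=\{r<\rho\}$ and $R=\la+{\rm dist}(\cdot,x(t))$. The symbol $\les$ denotes an inequality up to a constant. In sections 2--6 this constant may depend on the solution.

\begin{lem}\label{l:structure}
Let $T$ be a simple singular time. After composing $u$ with an element of $O(3)$, there is a coordinate $z$ centered at the singular point, with $\varphi(0)=0$, in which $w(\cdot,t)$ has exactly one pole $x(t)$ for $t$ close to $T$, and the following hold.
\begin{itemize}
\item[(i)] The maps $\xi\mapsto w(x+\la\xi)$ and $\xi\mapsto p/(\la\xi)$ differ by $o(1)$ in $C^1_{loc}(\mathbb C,\Sp)$ as $t\uparrow T$. There is $w_0(t)\to0$ with $|w-w_0|\les\la/r+r^{19/20}$ for $r\ge2\la$.
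\item[(ii)] $|\ga|\les1$, \ $|\na\ga|+|u_t|\les R^{-1}$, \ and $|\na^ju|\les(\la R^{-2}+R^{-1/20})R^{1-j}$ for each $j\ge1$.
\item[(iii)] $|p'|\les\norm{u_t}_{L^2(\D_{2\la})}$, \ $|x'|+|p'|\les1$, \ and $\la+|x|\les\tau$. For a time interval $I$ we have $\int_I|x'|^2\les\int_{I'}\norm{u_t}^2_{L^2(\D_{2\la})}$, where $I'$ is $I$ extended to the left by $\sup_I\la^2$.
\item[(iv)] $\int_I\int_{\D_\rho}|u_t|^2\les\rho^2$ if $\rho$ is small and $|I|\le\rho^2$.
\end{itemize}
\end{lem}

\begin{proof}
There is one singular point and one bubble. After a reflection the bubble is holomorphic, so no antiholomorphic energy is lost. Hence $e(t)=|\bar\p u(t)|^2$ converges in $L^1(\Si)$ as $t\uparrow T$, and its integral over small discs is uniformly small. The usual point-picking argument for $(\p_t-\Delta)e\le C(e+e^2)$ now gives $|\ga|\les1$. This observation is due to Song and Waldron \cite{SWa}.

Next we use the similarity principle \cite{V}. On a small disc $\Omega$ about the singular point, write $\ga=A\cdot u$, where $A$ is a bounded $\mathfrak{sl}_2(\mathbb C)$-valued function acting by infinitesimal M\"obius transformations. Solve $G_\bz=AG$ by the Cauchy transform and a Neumann series. Then $G$ is close to the identity, is bounded in $W^{1,q}$ for every $q<\infty$, and converges uniformly as $t\uparrow T$. The map $h=G^{-1}\cdot u$ is holomorphic. At time $T$ its singularity is removable, because it has finite energy. So $u(T)$ is continuous. We rotate the target so that $w(0,T)=0$, and shrink $\Omega$ so that $w(\cdot,T)$ is small on $\Omega$.

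Since $\int_\Omega u(t)^*dA\to\int_\Omega u(T)^*dA+4\pi$, the function $h(t)$ has exactly one pole. This pole and its residue tend to $0$. Absorbing the regular part of $h$ and a constant matrix into $G$, we obtain on a smaller disc
\[
w=G(z,t)\cdot\frac{p_1(t)}{z-x_1(t)},\qquad G(z,t)\to I\ \text{ as }(z,t)\to(0,T),
\]
where $G(\cdot,t)$ is bounded in every $W^{1,q}$, and hence in $C^{19/20}$.

Let $R_1=|p_1|+|z-x_1|$. By this formula, $u(t)$ has small energy on the disc of radius $cR_1(z)$ about any $z$ near $0$, if $c$ is small. The dissipation over short time intervals is small, so the local energy identity shows that the same is true on the half disc during $[t-c^2R_1^2,t]$. By $\ep$-regularity, $|\na^ju|\les R_1^{-j}$ on a smaller parabolic disc. There \eqref{e:complex} is a linear parabolic system for the bounded section $\ga$, whence $|\na^j\ga|\les R_1^{-j}$ and $|\na^ju_t|\les R_1^{-j-1}$. The oscillation of $u(t)$ on the disc is $\les|p_1|/R_1+R_1^{19/20}$. Elliptic estimates for $\Delta u+|\na u|^2u=u_t$ then give (ii) with $(p_1,x_1)$ in place of $(p,x)$. The rescaled maps therefore converge in $C^1_{loc}$. Hence the pole is unique, $p/p_1\to1$ and $(x-x_1)/\la\to0$. This proves (i) and (ii).

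The bound for $p'$ follows from \eqref{e:dp}, and $|x'|\les\la|u_t(x,t)|$. Both are bounded by (ii). The integral bound for $x'$ is the interior estimate at scale $\la$ for the solution $u_t$ of the linearized flow. Finally, (iv) follows by pairing the second equation in \eqref{e:complex} with $\chi^2\ga$, where $\chi$ is a cutoff function at scale $\rho$.
\end{proof}

\section{The background map}

In sections 3--6, $T$ is a simple singular time. Fix $K\ge10$ and $t_0<T$, and put
\[
\de=\de(t)=\tau/K .
\]
A \emph{weight} is a positive locally Lipschitz function $\mu$ on $[t_0,T)$ with
\[
\frac1{2\tau}\le-\frac{\mu'}{\mu}\le\frac1\de .
\]
Sums, maxima and minima of weights are weights. A weight changes by a bounded factor on an interval of length $\de$, and $\int_t^T\mu/\de\le2K\mu(t)$. The least weight above a function $F\ge0$ is
\begin{equation}\label{e:least}
\widehat F(t)=\max\Big\{\sup_{t'\le t}F(t')(\tau/\tau')^K,\ \sup_{t'\ge t}F(t')(\tau/\tau')^{1/2}\Big\},\qquad\tau'=T-t'.
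\end{equation}

Let $M$ be a large constant. A \emph{background} is a smooth map $U$ into $\Sp$ which solves, for $t\ge t_0$,
\begin{equation}\label{e:background}
U_t=\Delta U+|\na U|^2U+f,\qquad f=\frac M\de(\Phi Y)\times U,\qquad Y=U\times u,\qquad\Phi=e^{\de\Delta/M^2}.
\end{equation}
The term $f$ is smoothing and tangent to $\Sp$, so $U$ exists as long as $\na U$ stays bounded. Put $d=u-U$. We shall assume that for a weight $\mu$, and with $B\ge1$ equal either to a constant or to $\de^{-3/5}$,
\begin{equation}\label{e:H}
\begin{gathered}
\norm{\na U}_\infty\le\de^{-1/10},\qquad\norm{\na U}_\infty^2+\norm{\na^2U}_\infty+\norm{U_t}_\infty\le B\le\de^{-3/5},\\
\la\le\mu\le\de^{19/20},\qquad B\tau+B\de\log(1/\mu)\le\ep_0,
\end{gathered}
\end{equation}
and that
\begin{equation}\label{e:H0}
\de^{-1/6}\norm d_{3/2}+\norm d_2\le\mu\qquad\text{at }t=t_0 .
\end{equation}

\begin{lem}\label{l:outer}
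There are $M$ and $\ep_0$ with the following property. If $t_0$ is close to $T$, \eqref{e:H0} holds, and \eqref{e:H} holds on $[t_0,t_1]$, then on this interval
\begin{equation}\label{e:outer}
\norm d_{3/2}\les\de^{1/6}\mu,\quad\norm d_2\les\mu\sqrt{\log(1/\mu)},\quad\norm{\Phi Y}_{H^j}+\sqrt\de\,\norm{\na^j\Phi Y}_\infty\les\de^{-j/2}\mu .
\end{equation}
For $t\ge t_0+\de(t_0)$ and each fixed $\ep>0$ we also have
\begin{equation}\label{e:annulus}
|d|+\sqrt\de\,|\na d|\les\mu/\sqrt\de\qquad\text{outside }\D_{\ep\sqrt\de}.
\end{equation}
None of the constants, nor the required closeness of $t_0$ to $T$, depends on $K$.
\end{lem}

\begin{proof}
\emph{Step 1: The equation for $Y$.} Subtract $U\times U_t={\rm div}(U\times\na U)+U\times f$ from $u\times u_t={\rm div}(u\times\na u)$. Since $Y=U\times d$, this gives
\begin{equation}\label{e:Y}
Y_t-\Delta Y+\frac M\de Y=\frac M\de(1-\Phi)Y+{\rm div}\,H+G,
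\end{equation}
where
\[
H=d\times\na(u+U),\qquad G=-d\times(u_t+U_t)+\frac M\de(U\cdot\Phi Y)U .
\]
Let $Q_1$ and $Q_2$ be one plus the suprema up to the present time of
\[
\mu^{-1}\de^{-1/6}\norm Y_{3/2}\qquad\text{and}\qquad\mu^{-1}\sup_{0<h\le\de}\sqrt h\,\norm{\na e^{h\Delta}Y}_2 .
\]
By continuity it suffices to bound them while $\norm d_{3/2}\le\de^{1/6+9/10}$. Then the mean of $|d|$ over each disc of radius $\sqrt\de$ is small. By Lemma \ref{l:structure}(ii) and \eqref{e:H}, it follows that $|d|\le1$ outside $\D_{L\la}$ for a fixed large $L$. Thus $|d|\les|Y|$ there, and $\norm d_{3/2}\les\de^{1/6}Q_1\mu$. Next,
\[
\norm Y_2^2=\norm{e^{\de\Delta}Y}_2^2+2\int_0^\de\norm{\na e^{h\Delta}Y}_2^2\,dh .
\]
Using $\norm{\na Y}_2\les\de^{-1/10}$ for $h\le\mu^4$, we get $\norm d_2\les(Q_1+Q_2)\mu\sqrt{\log(1/\mu)}$.

\smallskip\noindent
\emph{Step 2: The sources.} We claim that $\int|d|\,\la R^{-2}\les\la+\norm d_{3/2}$. On $\{R\ge\sqrt\la\}$ this is H\"older's inequality. On $\{R\le\sqrt\la\}$ it follows from the bound $|d|\les\la/R+\la^{1/3}+\la^{-2/3}\norm d_{3/2}$, which is obtained by integrating $\na d$. Therefore
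\[
\norm H_1\les\la+\de^{-1/10}\norm d_{3/2}\les(1+\de^{1/15}Q_1)\mu .
\]
Write $G=G_1+G_2$, where $G_2$ equals $-d\times u_t$ on $\D_{\sqrt\de}$ and vanishes elsewhere. As $U\cdot Y=0$, we have $\norm{U\cdot\Phi Y}_1\les\sqrt\de\,\norm{\na U}_\infty\norm Y_1$. Together with $|U_t|\le\de^{-3/5}$ and $|u_t|\les1/R$, this gives
\[
\norm{G_1}_1\le C_M\,\de^{-1/2+1/15}Q_1\mu .
\]
By Lemma \ref{l:structure}(iv), on each time interval $I$ of length $\de$,
\[
\norm{G_2}_{L^2(I,L^1)}\les\sqrt\de\,\sup_I\norm d_2\les\sqrt{\ep_0}\,(Q_1+Q_2)\mu .
\]

\noindent
\emph{Step 3: Duhamel's formula.} If $t'<t$ and $\vartheta=\int_{t'}^t\de^{-1}$, then $\mu(t')\le e^\vartheta\mu(t)$, $\de(t')\le e^\vartheta\de(t)$ and $t-t'\ge\vartheta\de(t)$. The factor $e^{-M\vartheta}$ coming from the left side of \eqref{e:Y} absorbs this growth. We use the heat kernel bounds
\[
\norm{\na^je^{h\Delta}}_{L^a\to L^b}\les h^{-j/2-1/a+1/b},\qquad\norm{e^{h\Delta}(1-e^{h'\Delta})}_{L^{3/2}\to L^{3/2}}\les\min\{1,h'/h\},
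\]
where a divergence counts as one derivative. Taking the $L^{3/2}$ norm in Duhamel's formula gives
\[
Q_1\le C+C\frac{\log M}MQ_1+C_M\big(\de(t_0)^{1/15}+\sqrt{\ep_0}\big)(Q_1+Q_2).
\]
For $Q_2$, the kernels acting on $H$, on $G$ and on $Y$ are bounded by $(h+t-t')^{-3/2}$, $(h+t-t')^{-1}$ and $(h+t-t')^{-2/3}$ respectively. The first has $L^1_{t'}$ norm $\les h^{-1/2}$, and the second has $L^2_{t'}$ norm $\les h^{-1/2}$. Hence
\[
Q_2\le C_MQ_1+C_M\sqrt{\ep_0}\,Q_2 .
\]
Choosing first $M$, and then $\ep_0$ and $t_0$, we bound $Q_1+Q_2$. This proves \eqref{e:outer}.

Finally, $d_t-\Delta d=(\na(u+U)\cdot\na d)u+|\na U|^2d-f$. Outside $\D_{\ep\sqrt\de/2}$ the coefficients are bounded at scale $\sqrt\de$, and $|f|\les\mu\de^{-3/2}$. So \eqref{e:annulus} follows from interior estimates.
\end{proof}

\begin{lem}\label{l:exist}
Fix $K$, and let $t_0$ be close to $T$ depending on $K$. Let $\mu$ be the least weight with $\mu\ge\la$ and $\mu(t_0)\ge\de(t_0)^{19/20}$. There is a background on $[t_0,T)$ which satisfies \eqref{e:H} and \eqref{e:H0} with $B=\de^{-3/5}$, and
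\begin{equation}\label{e:Ubounds}
|\na^jU|\le C_{K,j}\,\de^{9/20-j/2}\qquad(j\ge1).
\end{equation}
\end{lem}

\begin{proof}
Since $\de^{19/20}$ is a weight above $\la$, we have $c(t_0)\tau^K\le\mu\le\de^{19/20}$, and the second line of \eqref{e:H} holds. Let $U(t_0)$ be equal to $u(t_0)$ outside $\D_{2\sqrt\de}$ and constant on $\D_{\sqrt\de}$, interpolating by a cutoff function. By Lemma \ref{l:structure}, \eqref{e:H0} and \eqref{e:Ubounds} hold at $t_0$. As long as \eqref{e:H} holds, Lemma \ref{l:outer} gives $|f|\les\de^{-11/20}$ and $|\na f|\les\de^{-21/20}$. The Bochner formula and the maximum principle give
\[
\frac d{dt}\norm{\na U}_\infty\les1+\norm{\na U}_\infty^3+\de^{-21/20}.
\]
Thus \eqref{e:Ubounds} holds for $j=1$, and for higher $j$ by parabolic estimates at scale $\sqrt\de$. These bounds improve the first line of \eqref{e:H}, so the background continues up to $T$.
\end{proof}

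\section{The motion of the bubble}

Let $U$ be a background on $[t_0,T)$ which satisfies \eqref{e:H} and \eqref{e:H0}. Let $W$ and $F$ be the expressions of $U$ and $f$ in the stereographic coordinate. By \eqref{e:H} and \eqref{e:outer}, $W=o(1)$ on the disc $|z|\le|x|+2\sqrt\de$. Here and in the rest of this section, $o(1)$ tends to zero as $t\uparrow T$, uniformly in $K$. Put
\[
a(t)=W_\bz(0,t),\qquad Z=w-W,\qquad V=Z_t,\qquad\Xi=Z_\bz+a\eta .
\]
Here $\eta=\eta(r)$ equals $1$ for $r\le\de^{3/4}$, vanishes for $r\ge\de^{2/3}$, and is affine in $\log r$ in between. We regard $V$ and $\Xi$ as sections of $u^*T\Sp$. They extend across the pole, since $V=w_t-W_t$, $\Xi=\ga-(W_\bz-a\eta)$, and $\p_w$ is a smooth vector field on $\Sp$. Let $\chi=\chi(r)$ equal $1$ on $\D_{\ep\sqrt\de/2}$ and be supported in $\D_{\ep\sqrt\de}$, where the small constant $\ep$ is fixed below.

\begin{prop}\label{p:motion}
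Let $\nu$ be a weight with
\begin{equation}\label{e:nu}
\nu\ge\mu+\frac{\de|a|+\de^2|a'|}{\sqrt{\log(1/\de)}},\qquad\nu(t_0)\ge\de(t_0)^{9/10},
\end{equation}
and put $\cD=\nu/\de+|x'|+\norm{\chi V}_2+\norm{D_z(\chi\Xi)}_2$. There is a function $P(t)$ such that for $t\ge t_0+2\de(t_0)$,
\begin{gather}
\int_t^{t+\de}\cD^2\les\nu^2/\de,\qquad|x|\les K\nu,\label{e:diss}\\
P=(1+o(1))\,p\,\log(\sqrt\de/\la)+O(\nu),\qquad P'=(2+o(1))\,a+O(\cD).\label{e:P}
\end{gather}
The constants do not depend on $K$.
\end{prop}

\begin{proof}
\emph{Step 1: Equations.} Let $\Ga^W$ denote the expression $\Ga_z$ formed with $W$. Subtracting the equations of $w$ and $W$ gives
\begin{equation}\label{e:V}
e^{2\varphi}(V+F)=4D_z\Xi-4a\eta_z+4S,\qquad S=(\Ga_z-\Ga^W)(a\eta-W_\bz)+a\eta\Ga^W .
\end{equation}
A direct computation also gives
\begin{equation}\label{e:Xi}
D_t\Xi=D_\bz V+(a\eta)_t+\frac{2\bar w}{1+|w|^2}\big((W_\bz-a\eta)V-W_t\,\Xi\big).
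\end{equation}
Let $\cG=\norm{\chi\Xi}_2$. We work at times $t\ge t_0+\de(t_0)$. By \eqref{e:annulus}, $|\Xi|\les\mu/\de$ on $\D_{2\sqrt\de}\setminus\D_{\ep\sqrt\de/2}$. Hence
\begin{equation}\label{e:Zbar}
\norm{Z_\bz}_{L^2(2\la<r<2\sqrt\de)}\les\cG+\nu/\sqrt\de .
\end{equation}
Apply the identity $\norm{\na\psi}_2=2\norm{\psi_\bz}_2$ to the product of $rZ$ with a cutoff function for the annulus. With \eqref{e:outer}, we get
\begin{equation}\label{e:rdZ}
\norm Z_{L^2(3\la<r<\sqrt\de)}+\norm{r\na Z}_{L^2(3\la<r<\sqrt\de)}\les\mu\sqrt{\log(1/\mu)}+\nu+\sqrt\de\,\cG .
\end{equation}

\noindent
\emph{Step 2: The error $S$.} We have $|a\eta-W_\bz|\les B(r+|x|)+|a|(1-\eta)$. For the other factor there are two bounds:
\[
|\Ga_z-\Ga^W|_u\les\la R^{-2}+R^{-1/20}+\de^{-1/10},\qquad|\Ga_z-\Ga^W|\les|\na Z|+\sqrt B\,|Z|\quad(r\ge3\la).
\]
We use the second bound for the part of $S$ that contains $Br$, in the region $r\ge3\mu$. Everywhere else we use the first. By \eqref{e:rdZ}, the Cauchy-Schwarz inequality and $B\de\log(1/\mu)\le1$,
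\begin{equation}\label{e:S}
\begin{aligned}
\norm{\chi S}_2&\les B|x|+\de^{1/5}|a|+\nu/\de+B\sqrt\de\,\cG,\\
\int\chi|S|_uR^{-1}&\les B|x|+\de^{1/5}|a|+\nu/\de+\cG/\sqrt\de .
\end{aligned}
\end{equation}
Also $\norm{a\eta_z}_2\les|a|/\sqrt{\log(1/\de)}\le\nu/\de$, $\norm{\chi F}_2\les\mu/\de$, and $\norm{(a\eta)_t}_2\les\de^{-1/3}(|a|+\de|a'|)\les\nu\de^{-3/2}$.

\smallskip\noindent
\emph{Step 3: The energy estimate.} By \eqref{e:bochner} and the Poincar\'e inequality, $\cG\les\ep\sqrt\de\,\norm{D_z(\chi\Xi)}_2$, with a constant independent of $\ep$. Pair \eqref{e:Xi} with $\chi^2\Xi$, integrate by parts, and use \eqref{e:V} and Step 2. The terms containing $B\cG^2$ or $B^2\de\cG^2$ can be absorbed because $B\de$ is small. For a fixed small $\ep$ we obtain
\begin{equation}\label{e:gronwall}
(\cG^2)'+\frac{10}\de\cG^2+c\norm{\chi V}_2^2+c\norm{D_z(\chi\Xi)}_2^2\les\frac{\nu^2}{\de^2}+B^2|x|^2 .
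\end{equation}
At time $t_0+\de(t_0)$ we have $\cG\les\de^{2/5}\les\nu/\sqrt\de$, because $|\Xi|_u\les\de^{-1/10}$.

Let $N=\sup|x|/(K\nu)$. We may assume that $N<\infty$, by adding a small multiple of $\sqrt\tau$ to $\nu$ and removing it at the end. Since $B\tau\le\ep_0$, we have $B|x|\le\ep_0N\nu/\de$. Moreover $\norm{u_t}_{L^2(\D_{2\la})}\les\norm{\chi V}_2+\la B$. So \eqref{e:gronwall} and Lemma \ref{l:structure}(iii) give, for $t\ge t_0+2\de(t_0)$,
\[
\cG^2+\int_t^{t+\de}\cD^2\les(1+\ep_0N)^2\nu^2/\de,\qquad|x(t)|\le\int_t^T\cD\les(1+\ep_0N)K\nu .
\]
For earlier times $|x|\les\tau\les K\nu$, by \eqref{e:nu}. Decreasing $\ep_0$ if necessary, we conclude that $N\les1$. This proves \eqref{e:diss} and $\cG\les\nu/\sqrt\de$.

\smallskip\noindent
\emph{Step 4: The function $P$.} Let $\eta_0=\eta_0(r/\la)$ vanish for $r\le2\la$ and equal $1$ for $r\ge3\la$. Put $\Psi=1/(z-x)$ and
\[
P=\frac1{2\pi}\int\chi\eta_0\,Z\,\overline\Psi\,dA=\int_0^\infty\chi\eta_0\,m(r)\frac{dr}r,\qquad m(r)=\frac1{2\pi i}\oint_{\p\D_r}Z\,dz .
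\]
By Lemma \ref{l:structure}(i), $m(2\la)=(1+o(1))p$. By Stokes' theorem and \eqref{e:Zbar}, $|m(r)-m(2\la)|\les r\nu/\sqrt\de$. This gives the first formula in \eqref{e:P}.

When we differentiate $P$, the derivative of $\chi$ contributes $O(\mu/\de)$ and that of $\eta_0$ contributes $O(|x'|+|p'|)$. The derivative of $\Psi$ contributes $O(|x'|)$. Indeed, $\Psi^2$ has mean zero on circles, and $Z$ differs from a constant by $O(\la/r+r^{19/20}+\sqrt B\,r)$. Thus
\[
2\pi P'=\int\chi\eta_0V\overline\Psi+O(\cD).
\]

Now view $\Psi$ as a section. It is Lipschitz across the pole and satisfies $|\Psi|_u+|D_\bz\Psi|_u\les1/R$. Pair \eqref{e:V} with $\chi\Psi$. For $r\ge2\la$, the factor $e^{2\varphi}(1+|w|^2)^{-2}$ differs by $O(\la/r+r^{19/20})$ from a number $1+o(1)$ that depends only on $t$. Hence the left side is $(1+o(1))\int\chi\eta_0V\overline\Psi+O(\cD)$. On the right side,
\[
\Big|\int\ip{D_z\Xi,\chi\Psi}_u\Big|\les\frac\mu\de+\int\chi|\Xi|_uR^{-1}\les\frac\mu\de+\sqrt\de\,\norm{D_z(\chi\Xi)}_2\les\cD,
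\]
by \eqref{e:bochner} and the Sobolev inequality. The term with $S$ is $O(\cD)$ by \eqref{e:S}. Finally $\eta_z\overline\Psi=\eta'(r)/2r$ has a fixed sign and integral $-\pi$, so the remaining term is $(4\pi+o(1))a$. This proves the second formula in \eqref{e:P}.
\end{proof}

To control $a$, we switch off the feedback. For $\sigma\in[t_0,T)$ let $U^\sigma$ be the solution of \eqref{e:flow} with $U^\sigma(\sigma)=U(\sigma)$, and put $a^\sigma(t)=W^\sigma_\bz(0,t)$. In the two situations considered below, $U^\sigma$ exists on $[\sigma,T]$. Its derivative $\p_\sigma U^\sigma$ solves the linearized equation with initial value $f(\sigma)$, and
\begin{equation}\label{e:a}
a(t)=a^t(t)=a^{t_0}(t)+\int_{t_0}^t\p_\sigma a^\sigma(t)\,d\sigma .
\end{equation}
We write $c_m(\sigma)=\p_t^ma^\sigma(T)/m!$ for the Taylor coefficients of $a^\sigma$ at $T$.

\section{Singularities of infinite order do not occur}

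\begin{thm}\label{t:flat}
There is an integer $n$ such that $\limsup_{t\uparrow T}\la/\tau^n=\infty$.
\end{thm}

The proof uses the flow in complex time. We regard \eqref{e:flow} as a polynomial equation for maps into $\mathbb C^3$.

\begin{lem}\label{l:complex}
For each $C_0$ there is $r_1>0$ such that, for initial values with $H^7$ norm at most $C_0$, equation \eqref{e:flow} has a bounded holomorphic $H^7$-valued solution on the disc $\{|\zeta|^2<r_1{\rm Re}\,\zeta\}$. It depends holomorphically on the initial value. Solutions of the linearized equation satisfy
\[
\norm{v(\zeta)}_{H^i}\les\min\big\{\norm{v(0)}_{H^i},\ ({\rm Re}\,\zeta)^{-i/2}\norm{v(0)}_2\big\},\qquad0\le i\le5 .
\]
\end{lem}

\begin{proof}
For small $\zeta$ we have $\norm{e^{\zeta\Delta}}_{H^6\to H^7}\les({\rm Re}\,\zeta)^{-1/2}$. So the Duhamel integral along the segment $[0,\zeta]$ has norm $\les|\zeta|({\rm Re}\,\zeta)^{-1/2}\le\sqrt{r_1}$ from $H^6$ to $H^7$. The nonlinearity is a polynomial map from $H^7$ to $H^6$, and the contraction principle applies. On the ray $\zeta=\rho e^{i\vartheta}$ a linearized solution satisfies
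\[
\frac d{d\rho}\norm v_{H^i}^2+\cos\vartheta\,\norm v_{H^{i+1}}^2\le\frac C{\cos\vartheta}\norm v_{H^i}^2,
\]
and $\rho/\cos\vartheta\le r_1$. The stated bounds follow in the usual way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
Suppose that $\la=O(\tau^n)$ for every $n$. We divide the argument into four steps.

\smallskip\noindent
\emph{Step 1: The induction.} By \eqref{e:outer}, any background as in Lemma \ref{l:outer} satisfies the standard energy inequality
\begin{equation}\label{e:H7}
\frac d{dt}\norm U_{H^7}\les\big(1+\norm{\na U}_\infty^4+\mu\de^{-9/2}\big)\norm U_{H^7}.
\end{equation}
Apply Lemma \ref{l:exist} with $K=30$. Now $\mu\les\tau^{30}$, so this background is bounded in $H^7$ up to time $T$, say by $C_0/2$, and $\norm d_2\les\tau^{29}$.

Take $t_1$ close to $T$. Put $\ell_j=2^j\cdot50\log(1/\tau_1)$, choose $K_j\in\mathbb N+\frac12$ with $|K_j-\ell_j^{3/2}|\le1$, and define times $t_j=T-\tau_j$ by
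\[
\tau_{j+1}=\tau_j\exp(-4\ell_j/K_j).
\]
Since $\sum\ell_j/K_j$ is small, $\tau_j\ge\tau_1/2$ for all $j$. We prove by induction that
\begin{equation}\label{e:stage}
\la\le\min\{e^{-\ell_j},(\tau/K_j)^{20}\}\ \text{ for }t\ge t_j,\qquad\norm{u(t_j)-U_j}_2\le(\tau_j/K_j)^{21},
\end{equation}
for some smooth maps $U_j:\Si\to\Sp$. This holds for $j=1$, with $U_1$ the value at $t_1$ of the background above. If it holds for all $j$, then $\la$ vanishes at $\lim t_j<T$, which is absurd.

Assume \eqref{e:stage}. Let $K=K_j=n+\frac32$ and $t_0=t_j$, and put
\[
\Lambda=\max\Big\{1,\ \sup_{t\ge t_0}\la\,(\tau_0/\tau)^K\Big\}<\infty,\qquad\bar\mu=\Lambda(\tau/\tau_0)^K,\qquad\mu=\min\{\bar\mu,\de^{20}\}.
\]
Consider the background starting from $U_j$. Each $U_{j+1}$ will be its value at $t_{j+1}$. Hence \eqref{e:H7}, applied to the concatenation of these backgrounds, keeps the $H^7$ norm below $C_0$ up to time $T$, provided that $t_1$ is close to $T$. So \eqref{e:H} holds with $B$ a fixed constant; note that
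\[
\de\log(1/\mu)\le\max\{\tau\log(\tau_0/\tau),\,20\de\log(1/\de)\}
\]
is small. We will show that $\Lambda=1$. Then $\la\le e^{-4\ell_j}(\tau/\tau_{j+1})^{K_j}$ for $t\ge t_{j+1}$, and $\mu(t_{j+1})\le e^{-4\ell_j}$. Together with \eqref{e:outer}, this gives \eqref{e:stage} for $j+1$.

\smallskip\noindent
\emph{Step 2: Expansion of $a$.} Let $\varrho=T-\sigma$. By Lemma \ref{l:complex}, $a^\sigma$ is holomorphic on the disc $|\zeta-T|<\varrho$, and it is bounded there together with its derivative. By \eqref{e:outer}, $\norm{f(\sigma)}_{H^i}\les\mu\de^{-1-i/2}$. Hence
\[
\norm{\p_\sigma U^\sigma(\zeta)}_{H^i}\les\mu\de^{-1}\big(\de+{\rm Re}(\zeta-\sigma)\big)^{-i/2},\qquad0\le i\le5,
\]
where $\mu$ and $\de$ are evaluated at $\sigma$. Using $\norm\cdot_\infty^2\les\norm\cdot_2\norm\cdot_{H^2}$ and the linearized equation, we find at the boundary point $\zeta=T-\varrho e^{i\vartheta}$, $|\vartheta|\le\pi$, that
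\begin{equation}\label{e:kernel}
|\p_\zeta^i\p_\sigma a^\sigma(\zeta)|\les\bar\mu(\sigma)\Big(\frac K\varrho\Big)^{2+i}\frac1{1+K\vartheta^2},\qquad i=0,1 .
\end{equation}
In particular $\p_\sigma c_m=O(\varrho^{K-2-m})$ for fixed $K$, and this is integrable for $m\le n$. Let $\Pi$ denote the Taylor polynomial of degree $n$ at $T$, and let $a^*=\lim_{\sigma\uparrow T}\Pi a^\sigma$. By \eqref{e:a},
\[
a(t)-a^*(t)=(1-\Pi)a^{t_0}(t)+\int_{t_0}^t(1-\Pi)\p_\sigma a^\sigma(t)\,d\sigma-\int_t^T\Pi\,\p_\sigma a^\sigma(t)\,d\sigma .
\]
Let $h$ be holomorphic on $|\zeta-T|<\varrho$ and continuous up to the boundary. Cauchy's formula bounds $|(1-\Pi)h(t)|$ when $\tau<\varrho$, and $|\Pi h(t)|$ when $\tau>\varrho$, by
\[
\Big(\frac\tau\varrho\Big)^{n+1}\int_{-\pi}^\pi\frac{|h(\zeta)|\,\varrho\,d\vartheta}{|\zeta-t|},\qquad\text{where }|\zeta-t|\gtrsim|\varrho-\tau|+\sqrt{\varrho\tau}\,|\vartheta| .
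\]
We substitute $\varrho=y\tau$ and use $K=n+\frac32$. The two integrals over $\sigma$ are then bounded by a constant times
\[
\frac{\bar\mu(t)\,\tau}{\de^2}\int_{-\pi}^\pi\int_0^\infty\frac{y^{-1/2}\,dy\,d\vartheta}{(1+K\vartheta^2)(|y-1|+\sqrt y\,|\vartheta|)}\les\frac{\bar\mu(t)}\de\sqrt K\log K .
\]
For $t\ge t_0+\de(t_0)$, the first term is $\les(\tau/\tau_0)^{n+1}\log K$. This is smaller still, since $\Lambda\ge1$. We treat $a'$ in the same way, using $i=1$ in \eqref{e:kernel} and Taylor polynomials of degree $n-1$. The additional term $\p_\sigma a^\sigma(t)|_{\sigma=t}$ is $O(\bar\mu/\de^2)$. Thus, with a constant independent of $K$,
\begin{equation}\label{e:expansion}
\de|a-a^*|+\de^2|(a-a^*)'|\les\bar\mu\sqrt K\log K\qquad\text{for }t\ge t_0+\de(t_0).
\end{equation}

\noindent
\emph{Step 3: $a^*=0$.} Otherwise $a^*$ vanishes at $T$ to some order $m\le n$. As $\bar\mu/\de=O(\tau^{n+1/2})$, we get $a\sim c(t-T)^m$ with $c\ne0$, and $a'=O(\tau^{m-1})$. Apply Proposition \ref{p:motion} with $\nu=C\tau^{m+1}/\sqrt{\log(1/\de)}$, where $C$ is large. Integrating $P'$ from $t$ to $T$ shows that $|P|\gtrsim\tau^{m+1}$ near $T$. But the first formula in \eqref{e:P} gives $P=o(\tau^{m+1})$, because $\la$ vanishes to infinite order. So $a^*=0$.

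\smallskip\noindent
\emph{Step 4: $\Lambda=1$.} By \eqref{e:expansion}, the weight $\nu=C\bar\mu\sqrt K\log K$ satisfies \eqref{e:nu} and $\nu\ge\de|a|$, with $C$ independent of $K$. (For $t\le t_0+\de(t_0)$ this is trivial, since $\bar\mu\gtrsim1$ there.) Suppose that $\Lambda>1$. Then $\la(t_*)=\bar\mu(t_*)=:\la_*$ at some time $t_*$. As $\la_*\le e^{-\ell_j}$, we have $t_*\ge t_0+2\de(t_0)$. At the time $t_*+\de(t_*)$ we have $\la\le\bar\mu\le\la_*/e$. By the first formula in \eqref{e:P}, between these two times $|P|$ decreases by at least
\[
\tfrac12\la_*\log(\sqrt\de/\la_*)-C\nu(t_*).
\]
By the second formula and \eqref{e:diss}, it changes by $O(\nu(t_*))$. Hence $\log(\sqrt\de/\la_*)\les\sqrt K\log K$. In view of \eqref{e:stage} this means that
\[
\ell_j\les\ell_j^{3/4}\log\ell_j ,
\]
with a constant independent of $j$ and $t_1$. This is false if $t_1$ is close to $T$. The proof is complete.
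\end{proof}

\section{Quantization of the blow-up rate}

Let $R_j=2^j\la$ and $A_j=\{R_j\le R<R_{j+1}\}$ for $j\ge0$. The linearized flow will be controlled by
\[
\fm(t)=\frac{|x'|}\la+\sum_{j\ge0}R_j^{-1}\big\Vert\,|u_t|+|\ga||\na u|\,\big\Vert_{L^2(A_j)}.
\]
The next theorem contains part i) of Theorem \ref{main}.

\begin{thm}\label{t:rate}
There is an integer $k\ge1$ for which \eqref{e:regvar} holds. Moreover, for small $\tau$,
\begin{equation}\label{e:m}
\int_{T-\tau}^{T-\tau/2}\fm\,dt\les\sqrt s .
\end{equation}
\end{thm}

\begin{proof}
Take $n\ge9$ as in Theorem \ref{t:flat}, let $K=n+\frac32$, and take $U$ and $\mu$ from Lemma \ref{l:exist}. Constants may now depend on $K$ and $t_0$.

\smallskip\noindent
\emph{Step 1: The Taylor coefficients.} The solutions $U^\sigma$ obey \eqref{e:Ubounds} on $[\sigma,T]$, with $\de$ evaluated at $\sigma$. By \eqref{e:outer} and parabolic estimates at scale $\sqrt{T-\sigma}$,
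\begin{equation}\label{e:dsigma}
|\p_\sigma\p_t^ma^\sigma(t)|\les\mu(\sigma)(T-\sigma)^{-2-m},\qquad\sigma\le t\le T,\quad m\le n+1 .
\end{equation}
Put
\[
X_m=\tau^{m+1}|c_m(t)|\ \ (0\le m\le n),\qquad X_{n+1}=\tau^{n+5/4},\qquad X=\sum_{m=0}^{n+1}X_m .
\]
As $\mu/\tau^K$ is nondecreasing and $K<n+2$, integrating \eqref{e:dsigma} gives $|\p_t^{n+1}a^\sigma|\les\mu(\sigma)(T-\sigma)^{-n-2}$. Taylor's formula and \eqref{e:dsigma} now yield
\begin{equation}\label{e:modes}
\tau\Big|a-\sum_{m\le n}c_m(t)(t-T)^m\Big|\les\mu,\qquad\tau^2|a'|\les X+\mu,\qquad\tau^{m+1}\Big|\frac{dc_m}{ds}\Big|\les\mu .
\end{equation}
The exponents $m+1$ and $n+\frac54$ lie strictly between $\frac12$ and $K$. Therefore, integrating the last inequality forward and backward, we find that the least weight \eqref{e:least} above $X$ satisfies $\widehat X\les X+\mu$. Since also $\tau^K=o(X)$, formula \eqref{e:least} shows that for a bounded function $F\ge0$,
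\begin{equation}\label{e:small}
F=o(X+\mu)\quad\Longrightarrow\quad\widehat F=o(X+\mu).
\end{equation}

\noindent
\emph{Step 2: $\mu=o(X)$.} Apply Proposition \ref{p:motion} with $\nu$ a large multiple of the sum of $\mu$ and the least weight above $X/\sqrt s$. By \eqref{e:small}, $\nu\les\mu+o(X+\mu)$. Since $P\to0$ as $t\uparrow T$, \eqref{e:diss} and \eqref{e:P} give
\begin{equation}\label{e:integrated}
(1+o(1))\,p\,\log(\sqrt\de/\la)=-\int_t^T(2+o(1))\,a\,dt'+O(\nu).
\end{equation}
The right side is $O(X+\mu)$, and $\log(\sqrt\de/\la)\gtrsim s$. Thus $\la=o(X+\mu)$. By \eqref{e:small} and the definition of $\mu$, we get $\mu=o(X+\mu)$. Hence $\mu+\nu=o(X)$.

\smallskip\noindent
\emph{Step 3: One coefficient dominates.} We argue as in \cite{MZ}. By \eqref{e:modes}, $dX_m/ds=-(m+1)X_m+o(X)$ for $m\le n$. For $j\le n$, the ratio $q=\sum_{m>j}X_m/\sum_{m\le j}X_m$ therefore satisfies
\[
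\frac{dq}{ds}\le-\frac q4+o(1)(1+q)^2
\]
wherever it is finite. So it tends either to $0$ or to $\infty$. Consequently $X_j/X\to1$ for some $j\le n+1$. The case $j=n+1$ would give $\la\les\tau^{n+5/4}$, contrary to the choice of $n$. So $j\le n$, and we put $k=j+1$.

Now $c_j^{-1}dc_j/ds\to0$ and $a=(1+o(1))c_j(t)(t-T)^j$. By \eqref{e:integrated},
\[
p\,\log(\sqrt\de/\la)=\Big(\frac2k+o(1)\Big)c_j(t)(t-T)^k .
\]
It follows that $\la=\tau^{k+o(1)}$ and $\log(\sqrt\de/\la)=(k-\frac12+o(1))s$. This proves \eqref{e:regvar}.

\smallskip\noindent
\emph{Step 4: Proof of \eqref{e:m}.} We now know that $X$ is comparable to $s\la$. Since $\frac12<k<K$, \eqref{e:regvar} and \eqref{e:least} give $\mu\les\la$ and $\nu\les\sqrt s\,\la$. Let $\xi=|\chi\Xi|_u$. By \eqref{e:bochner}, $\norm{\na\xi}_2+\norm{\beta\xi}_2\les\cD$. As $|\beta|_u\gtrsim1/\la$ on $\D_\la$, the Poincar\'e inequality on dyadic discs gives $\norm\xi_{L^2(A_j)}\les(1+j)R_j\cD$. Where $\chi=1$ we have
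\[
|u_t|\les|V|_u+B,\qquad|\ga|_u\les\xi+B(R+|x|)+|a|(1-\eta).
\]
Elsewhere we use Lemma \ref{l:structure}(ii). Recall that $|x|\les\sqrt s\,\la$, $|a|\les\de^{-1/10}$ and $B=\de^{-3/5}$. Summing over $j$, we obtain $\fm\les\cD/\la+\tau^{-3/4}$. Now \eqref{e:m} follows from \eqref{e:diss}.
\end{proof}

\section{The linearized flow near a simple singularity}

We need estimates that are uniform over families of solutions. Fix finitely many conformal charts, each with a compact subdisc, such that the interiors of the subdiscs cover $\Si$. Fix also a countable dense set of stereographic coordinates, of both orientations.

\begin{defn}
Given a chart and a stereographic coordinate from these collections, positive integers $A,A',k$, and rational numbers $\ep,\tau_0>0$, let $\cC$ be the set of $u_0\in C^\infty(\Si,\Sp)$ with the following properties. The maximal time satisfies $2\tau_0\le T\le A'$, and $|\na u|\le A'$ on $[0,T-\tau_0]$. For $0<\tau\le\tau_0$ there are a pole $x(t)$ in the subdisc and a number $p(t)$, satisfying \eqref{e:p} with the integral taken over $\D_{2\la}$, such that
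\begin{itemize}
\item[(a)] $w(x+\la\xi)$ is within $\ep$ of $p/(\la\xi)$ in $C^1(\{|\xi|\le1/\ep\},\Sp)$;
\item[(b)] $|\ga|\le A$, \ $|\na\ga|\le A/R$, \ $|\na u|\le A(\la R^{-2}+R^{-1/20})$, \ and $\tau^{k+1}\le\la\le A\tau$;
\item[(c)] $|p(T-\theta\tau)/p(T-\tau)-\theta^k|\le\ep\theta^k$ for $\frac12\le\theta\le1$;
\item[(d)] $\int_{T-\tau}^{T-\tau/2}\fm\,dt\le A\sqrt s$.
\end{itemize}
\end{defn}

For small $\ep$ and $\tau_0$, conditions (a) and (b) determine $x$ and $p$, which then depend smoothly on $t$ and on the solution. The set $\cC$ is closed, and $T$ is continuous on it. Indeed, (b) gives uniform gradient bounds before the limit of the singular times, so all the conditions pass to the limit, and $\la\le A\tau$ identifies the limiting singular time.

By Lemma \ref{l:structure} and Theorem \ref{t:rate}, if the first singular time of $u_0$ is simple, then there are $A$ and $k$ such that, for every $\ep$, $u_0$ belongs to such a set $\cC$, with $\tau_0$ as small as we like. Note here that a change of chart, or a small rotation of the stereographic coordinate, multiplies $p$ by a factor with a nonzero limit. It moves the pole by $O(\la)$, and the new pole again satisfies Lemma \ref{l:structure}(iii).

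In the rest of this section $u$ is a solution with $u_0\in\cC$, and constants are uniform over $\cC$. From (b) we have $|x'|\les1$ and $\fm\les1/\la$. Fix a time $t_1$, and let $\tau$ and $s$ now refer to $t_1$. Let $\psi$ be a function which equals $1$ within coordinate distance $2\sqrt\tau$ of $x(t_1)$, is comparable to $(1+{\rm dist}(\cdot,x(t_1))/\sqrt\tau)^{-4}$, and satisfies $|\na\psi|\les\psi/\sqrt\tau$. Let $\D$ be the disc of radius $\sqrt\tau$ about $x(t_1)$. Let $\chi_1$ equal $1$ on $\D$ and be supported in the doubled disc, and let $\chi_0$ be a fixed cutoff function of the chart, equal to $1$ near the subdisc. We choose $\psi$ and $\chi_1$ by rescaling fixed profiles. For $t\ge t_1$ put
\[
\ip{v,v'}=\int\psi\,\ip{v,v'}_u\,dv_g,\qquad\norm v^2=\ip{v,v},\qquad\Psi=\frac{\chi_1}{z-x(t)},\qquad\ell=\norm\Psi^2,\qquad e_i=\chi_0\,\p_iu,
\]
where $\p_1,\p_2$ are the real coordinate derivatives. The section $\Psi$ changes $p$, while the $e_i$ translate the bubble and satisfy $dp[e_i]=0$. Note that $\ell$ is comparable to $s$ as long as $T-t$ is comparable to $\tau$.

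Let $\kappa>0$ be small. We say that a section $v$ is \emph{aligned at $t_1$ with amplitude $\alpha\in\mathbb C\setminus\{0\}$} if, with the above objects taken at $t=t_1$,
\[
v=\alpha\Psi+b\cdot e+v^\circ,\qquad b\in\mathbb R^2,\qquad\norm{v^\circ}\le\kappa\sqrt\ell\,|\alpha|,\qquad|b|\le\tau^{-1/2}\sqrt\ell\,|\alpha| .
\]

\begin{prop}\label{p:cone}
Given $A$, $k$ and a small $\kappa$, there is $\omega\in(0,2^{-11})$ such that the following holds when $\ep$ and $\tau$ are small enough. Let $v$ solve the linearized flow and be aligned at $t_1$ with amplitude $\alpha$. Then $v$ is aligned at some time $t_2\in[T-2\omega\tau,T-\omega\tau]$ with amplitude $(1+O(\kappa))\alpha$. Moreover,
\[
\int_I|dp[v]-\alpha|\,dt\le\big(C\kappa|I|+o(\tau)\big)|\alpha|\qquad\text{for every interval }I\subset[t_1,T-\omega\tau],
\]
where $o(\tau)$ refers to $\tau\to0$. The constants multiplying $\kappa$ depend only on $A$ and $k$.
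\end{prop}

We first describe sections at a fixed time $t\in[t_1,T-\omega\tau]$. Put
\[
\cH=\norm{\bar\p v}+\tau^{-1/2}\norm v,\qquad\fn=s^{-1/2}\norm v+\la\tau^{-1/3}\cH .
\]

\begin{lem}\label{l:static}
Let $\ep$ and $\tau$ be small, and suppose that ${\rm Re}\ip{v,e_i}=0$ for $i=1,2$. Then $v=c\Psi+v_0+v_1$ on $\D$, where $c\in\mathbb C$, $v_0$ is a function with $\norm{\na v_0}_2\les\cH$, and
\begin{equation}\label{e:decomp}
|c|\les\fn,\qquad\norm{v_0}_{L^q(\D)}\le C_q\tau^{1/q}\cH\ \ (2\le q<\infty),\qquad\norm{v_1}_{L^4(A_j\cap\D)}\les2^{-j}R_j^{-1/2}\fn .
\end{equation}
Moreover $|dp[v]-c|\le\kappa|c|+C\mathcal E$, where $\mathcal E=\tau^{2/5}\norm v+\la\tau^{-1/10}\cH$, and
\begin{gather}
\int\psi\,|\ga||\na u||v|^2\les\fm\fn^2+\tau^{1/4}\cH^2,\label{e:quad}\\
\int\psi\Big(\frac{|x'|}{R^2}+\frac{|u_t|+|\ga||\na u|}R\Big)|v|\les\fm\fn+\tau^{-1/4}\cH .\label{e:lin}
\end{gather}
The constants may depend on $\kappa$ but not on $\omega$.
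\end{lem}

\begin{proof}
Let $\eta_0$ be as in section 4. On the support of $\chi_1\eta_0$ the function $w$ is bounded, and $v_\bz=D_\bz v+O(|v|)$. Let $v_0$ be the Cauchy transform of $\eta_0(\chi_1v)_\bz$, a function with $L^2$ norm $\les\cH$. Then $v_0$ has the stated bounds. Since $\la\ge\tau^{k+2}$, taking $q$ large gives
\begin{equation}\label{e:v0}
\norm{v_0}_{L^2(\D_\rho)}\les\rho\,\tau^{-1/20}\cH\qquad\text{for }\la\le\rho\le\sqrt\tau .
\end{equation}
The difference $\chi_1\eta_0v-v_0$ is the Cauchy transform of $v\,(\eta_0)_\bz$. With $N=\norm v_{L^2(\D_{5\la})}$ we therefore have
\begin{equation}\label{e:tail}
v=\frac c{z-x}+v_0+O\Big(\frac{N\la}{r^2}\Big)\ \text{ on }\D\setminus\D_{4\la},\qquad|c|+|dp[v]|\les N .
\end{equation}

Consider a sequence of such situations in which $\ep,\tau\to0$ and $\mathcal E=o(N)$. By the elliptic estimate for $D_\bz$, the rescaled sections $\la v(x+\la\xi)/N$ subconverge in $L^2_{loc}$ to a nonzero holomorphic section along a map $\xi\mapsto e^{i\vartheta}/\xi$. By \eqref{e:v0} and \eqref{e:tail}, the limit is $c_*\xi^{-1}+c_{**}\xi^{-2}$, where $c_*=\lim c/N$. The orthogonality passes to the limit, because by (b)
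\[
\int_{R>L\la}\psi|v||e_i|\les N/L+\mathcal E .
\]
Hence $c_{**}=0$. Thus $c_*\ne0$, and $dp[v]/c\to1$.

It follows that, for small $\ep$ and $\tau$, either $N\les\mathcal E$, or else $N\les|c|$ and $|dp[v]-c|\le\kappa|c|$. In both cases $N\les|c|+\mathcal E$, and the bound for $dp[v]$ holds. Taking the $L^2$ norm in \eqref{e:tail} over $4\la<r<\la\tau^{-1/4}$ gives
\[
\sqrt s\,|c|\les\norm v+N+\la\tau^{-1/3}\cH .
\]
Hence $N+|c|\les\fn$. Now \eqref{e:decomp} follows from \eqref{e:tail} and, on $\D_{4\la}$, from the elliptic estimate. In \eqref{e:quad} and \eqref{e:lin}, the part $c\Psi+v_1$ gives the terms with $\fm$, by the Cauchy-Schwarz inequality on each $A_j$. The part $v_0$ and the complement of $\D$ give the terms with $\cH$, by (b) and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cone}]
Write the solution as $v=v^\perp+b(t)\cdot e$ with ${\rm Re}\ip{v^\perp,e_i}=0$. The Gram matrix of $e_1,e_2$ is uniformly positive definite and $\ip{e_i,\Psi}=O(1)$. Put $\mathcal I=\ip{v^\perp,\Psi}$, and normalize so that $\sqrt\ell\,|\alpha|=1$ at $t_1$. Then at time $t_1$,
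\[
\norm{v^\perp}\les1,\qquad|b|\le\tau^{-1/2}+C,\qquad\mathcal I/\ell=(1+O(\kappa))\alpha .
\]
From now on $\cH$ and $\fn$ are formed with $v^\perp$. The number $\omega$ is fixed while $\tau\to0$.

\smallskip\noindent
\emph{Step 1: Energy estimate.} Differentiating \eqref{e:flow} shows that $(D_t+J)\p_iu=-2(\p_i\varphi)u_t$. By (b),
\[
\norm{(D_t+J)e_i}+\norm{\bar\p e_i}\les\sqrt s .
\]
We have
\begin{equation}\label{e:vperp}
(D_t+J)v^\perp=-b'\cdot e-b\cdot(D_t+J)e .
\end{equation}
Pair this with $v^\perp$. The term with $b'$ drops out. By \eqref{e:jacobi}, \eqref{e:quad} and $\la\fm\les1$,
\begin{equation}\label{e:energy}
\frac d{dt}\norm{v^\perp}^2+c\cH^2\les\Big(\frac1\tau+\frac\fm s\Big)\norm{v^\perp}^2+\sqrt s\,|b|\,\norm{v^\perp}.
\end{equation}
Next differentiate the relations ${\rm Re}\ip{v^\perp,e_i}=0$. Replace $D_te_i$ by $-Je_i$ plus the error estimated above, and integrate by parts once in both terms containing $J$. By \eqref{e:lin},
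\begin{equation}\label{e:b}
|b'|\les\fm\fn+\tau^{-1/4}\cH+\sqrt s\,|b| .
\end{equation}
By (d), $\int\fm\,dt\le C_\omega\sqrt s$ over $[t_1,T-\omega\tau]$. For small $\tau$, \eqref{e:energy} and \eqref{e:b} therefore give on this interval
\begin{equation}\label{e:bounds}
\norm{v^\perp}^2+\int\cH^2\,dt\le C_1,\qquad\int\big(\fm\fn+|b'|\big)\,dt\le C_\omega,
\end{equation}
where $C_1$ is independent of $\omega$.

\smallskip\noindent
\emph{Step 2: The amplitude is almost conserved.} By (a) and (b),
\[
\norm{\bar\p\Psi}\les\tau^{-1/2},\qquad|D_t\Psi|_u\les|x'|R^{-2}+|u_t|R^{-1}.
\]
Pairing \eqref{e:vperp} with $\Psi$ and using \eqref{e:lin}, we get
\[
|\mathcal I'|\les\tau^{-1/2}\cH+\fm\fn+|b'|+s|b| .
\]
So $\mathcal I$ changes by at most $C_\omega$, whereas $|\mathcal I(t_1)|$ is comparable to $\sqrt s$. By (a), (b) and (c), $\ell$ changes by a factor $1+O(\ep)+o(1)$. Thus $\mathcal I/\ell=(1+O(\kappa))\alpha$ throughout. By \eqref{e:decomp}, the coefficient $c$ of $v^\perp$ satisfies
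\begin{equation}\label{e:c}
|c-\mathcal I/\ell|\les(\fn+\sqrt\tau\,\cH)/\ell .
\end{equation}
Since $dp[v]=dp[v^\perp]$, the estimate for $dp[v]$ follows from Lemma \ref{l:static}, \eqref{e:bounds} and \eqref{e:c}.

\smallskip\noindent
\emph{Step 3: The remainder decays.} Let $v^\circ=v^\perp-(\mathcal I/\ell)\Psi$. Take any sequence of the situations under consideration with $\tau\to0$. Rescale parabolically, so that $\D$ becomes the unit disc and $[t_1,T]$ becomes $[0,1]$, and multiply sections by $\sqrt\tau$ to preserve their $L^2$ norms.

By \eqref{e:decomp}, \eqref{e:bounds} and \eqref{e:c}, $v^\circ-v_0\to0$ in $L^2(\D\times[0,1-\omega])$, and $v_0$ is bounded in $L^2_tH^1(\D)$. Away from the origin, $v^\perp-v^\circ\to0$, and $\na u$ and $u_t$ tend to zero in the rescaled variables. The right side of \eqref{e:vperp} tends to zero there in $L^1_tL^2$. By the Aubin-Lions lemma, a subsequence of $v^\circ$ converges in $L^2$ away from the origin to a solution $v_\infty$ of a heat equation with constant coefficients. The $H^1$ bound prevents concentration at the origin, so the convergence holds in $L^2(\D\times[0,1-\omega])$. It also shows that $v_\infty$ solves the heat equation across the origin, since a point has zero capacity. Hence $|v_\infty|\le C_2$ on the half disc for $t\in[\frac12,1-\omega]$, with $C_2$ independent of $\omega$.

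Let $\psi'$ be the function $\psi$ formed at a time $t_2\in[T-2\omega\tau,T-\omega\tau]$. Its rescaled integral is $O(\omega)$, and outside the half disc $\psi'\les\omega^2\psi$. We conclude that for small $\tau$ there is such a time $t_2$ at which
\[
\int\psi'|v^\circ|^2\le C_3\,\omega,
\]
with $C_3$ independent of $\omega$. Replacing $\Psi$ by the section formed at $t_2$ changes $(\mathcal I/\ell)\Psi$ by $o(1)$. We now choose $\omega$ so that $C_3\omega\le\kappa^2/4$. Finally, $|b|\le\tau^{-1/2}+C_\omega\le\frac12(2\omega\tau)^{-1/2}$ for small $\tau$. So $v$ is aligned at $t_2$ with amplitude $\mathcal I/\ell$.
\end{proof}

\section{Instability and generic global regularity}

\begin{thm}\label{t:interior}
If $\ep$ and $\tau_0$ are small enough depending on $A$ and $k$, then $\cC$ has empty interior in $C^\infty(\Si,\Sp)$.
\end{thm}

\begin{proof}
Suppose that $u_0$ is an interior point, and let $T_0$ be its singular time.

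\smallskip\noindent
\emph{Step 1: A two-parameter family.} Fix $t_1$ close to $T_0$. The adjoint of the linearized flow on $[0,t_1]$ is a parabolic system with smooth coefficients, so it has the backward uniqueness property \cite{LM}. Hence the linearized flow from time $0$ to time $t_1$ has dense range in $L^2$. Choose smooth sections $v_1,v_2$ of $u_0^*T\Sp$ whose evolutions at $t_1$ are very close to $\Psi$ and $i\Psi$. Let $u^y$ be the flow of
\[
\frac{u_0+y_1v_1+y_2v_2}{|u_0+y_1v_1+y_2v_2|},\qquad y\in\mathbb R^2 .
\]
For $y$ in a small closed disc $\Omega$, these initial maps belong to $\cC$. By continuity, for every $y\in\Omega$ and every unit vector $\mathbf n$, the solution $\p_{\mathbf n}u^y$ of the linearized flow is aligned at $t_1$ with amplitude at least $\frac12$ in modulus.

We iterate Proposition \ref{p:cone}. At each step the time to the singularity is multiplied by a number in $[\omega,2^{-10}]$, and the amplitude loses at most a factor $2$. So the amplitude at time $t$ has modulus $\gtrsim(T(y)-t)^{1/10}$, uniformly in $y$ and $\mathbf n$.

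\smallskip\noindent
\emph{Step 2: Two averages of $p$.} For small $\tau$ let $I_1=[T_0-4\tau,T_0-3\tau]$ and $I_2=[T_0-2\tau,T_0-\tau]$. On the open set $\Omega_\tau$ of interior points $y\in\Omega$ with $|T(y)-T_0|<\tau/2$, let $P_i(y)$ be the mean of $p^y$ over $I_i$. By (c),
\begin{equation}\label{e:ratio}
\frac{P_2}{P_1}=(1+O(\ep))\,\rho\Big(\frac{T(y)-T_0}\tau\Big),\qquad\rho(h)=\frac{\int_1^2(\xi+h)^k\,d\xi}{\int_3^4(\xi+h)^k\,d\xi}.
\end{equation}
The function $\rho$ is strictly increasing on $[-\frac12,\frac12]$ and takes values in $(0,1)$. On the other hand, $I_1\cup I_2$ meets at most two consecutive steps of the iteration. By Proposition \ref{p:cone},
\begin{equation}\label{e:dP}
\p_{\mathbf n}P_2=(1+O(\kappa))\,\p_{\mathbf n}P_1,\qquad|\p_{\mathbf n}P_1|\gtrsim\tau^{1/10}.
\end{equation}
In particular $P_1:\Omega_\tau\to\mathbb C$ is a local diffeomorphism.

\smallskip\noindent
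\emph{Step 3: Rotating the bubble.} Starting from $y(0)=0$, lift the path
\[
P_1(y(\vartheta))=(1+i\vartheta)P_1(0),\qquad0\le\vartheta\le\vartheta_0,
\]
where $\vartheta_0$ is small depending only on $k$. Since $|P_1(0)|\les\tau$, the lift has speed $\les\tau^{9/10}$. So it does not reach $\p\Omega$ when $\tau$ is small. By \eqref{e:dP}, along the lift $P_2=P_2(0)+i\vartheta(1+O(\kappa))P_1(0)$, and hence
\[
\frac{P_2}{P_1}=\frac{\rho(0)+i\vartheta}{1+i\vartheta}+O(\ep+\kappa\vartheta).
\]
Comparing moduli with \eqref{e:ratio} shows that $|T(y)-T_0|\le\tau/4$ along the lift. Thus the lift exists up to $\vartheta_0$. There
\[
{\rm Im}\,\frac{P_2}{P_1}=\frac{(1-\rho(0))\,\vartheta_0}{1+\vartheta_0^2}+O(\ep+\kappa\vartheta_0),
\]
whereas \eqref{e:ratio} says that this imaginary part is $O(\ep)$. Choosing first $\kappa$ and then $\ep$ small, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
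Part i) is contained in Lemma \ref{l:structure} and Theorem \ref{t:rate}. The initial maps with a simple first singular time are covered by countably many of the closed sets $\cC$ to which Theorem \ref{t:interior} applies. This proves ii).

For iii), we may assume that $\deg u_0=1$. If $E(u_0)<12\pi$, then $E_{\bar\p}(u_0)<4\pi$ and $E_\p(u_0)<8\pi$. Both quantities decrease along the smooth flow. So no antiholomorphic bubble can form, and the holomorphic bubbles have total degree at most one. Therefore a finite first singular time is simple. By ii) and Baire's theorem, the initial maps with a global smooth flow are dense in this class. They form a $G_\delta$ set, because smoothness on $[0,n]$ is an open condition for every $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHM} S. Angenent, J. Hulshof and H. Matano, \emph{The radius of vanishing bubbles in equivariant harmonic map flow from $D^2$ to $S^2$}, SIAM J. Math. Anal. 41 (2009).

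\bibitem{AOT} A. Azouani, E. Olson and E. S. Titi, \emph{Continuous data assimilation using general interpolant observables}, J. Nonlinear Sci. 24 (2014).

\bibitem{BHK} J. B. van den Berg, J. Hulshof and J. R. King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. 63 (2003).

\bibitem{BW} J. B. van den Berg and J. F. Williams, \emph{(In-)stability of singular equivariant solutions to the Landau-Lifshitz-Gilbert equation}, European J. Appl. Math. 24 (2013).

\bibitem{CDY} K.-C. Chang, W.-Y. Ding and R. Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).

\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).

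\bibitem{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995).

\bibitem{HLS} Y. He, Z. Li and C. Song, \emph{Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow}, arXiv:2610.34132.

\bibitem{K} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.

\bibitem{LW} F. Lin and C. Wang, \emph{Energy identity of harmonic map flows from surfaces at finite singular time}, Calc. Var. Partial Differential Equations 6 (1998).

\bibitem{LM} J.-L. Lions and B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. 8 (1960).

\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).

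\bibitem{MZ} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{Q} J. Qing, \emph{On singularities of the heat flow for harmonic maps from surfaces into spheres}, Comm. Anal. Geom. 3 (1995).

\bibitem{R} J. R{\aa}de, \emph{On the Yang-Mills heat equation in two and three dimensions}, J. Reine Angew. Math. 431 (1992).

\bibitem{RS1} P. Rapha\"el and R. Schweyer, \emph{Stable blowup dynamics for the $1$-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{RS2} P. Rapha\"el and R. Schweyer, \emph{Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow}, Anal. PDE 7 (2014).

\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, \emph{Topping's conjecture for solutions of harmonic map flow with isolated bubbles}, arXiv:2610.13746.

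\bibitem{SWa} C. Song and A. Waldron, \emph{Harmonic map flow for almost-holomorphic maps}, arXiv preprint (2020).

\bibitem{SW} C. Song and C. Wang, \emph{Heat flow of Yang-Mills-Higgs functionals in dimension two}, arXiv:1608.05463.

\bibitem{St} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).

\bibitem{T} P. Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004).

\bibitem{V} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\bibitem{W1} A. Waldron, \emph{Long-time existence for Yang-Mills flow}, Invent. Math. 217 (2019).

\bibitem{W2} A. Waldron, \emph{Weighted \L ojasiewicz inequalities and regularity of harmonic map flow}, arXiv:2504.07054.

\end{thebibliography}

\end{document}
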